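\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{chngcntr}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\numberwithin{equation}{section}
\setenumerate{label=\textup{(\roman*)}}

\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ZN}{\tfrac1N\ZZ}
\newcommand{\covol}{\operatorname{covol}}

\title[A short proof of the inverse theorem over cyclic groups]{A short proof of the quantitative inverse theorem for the Gowers $U^{s+1}$-norms over cyclic groups}
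\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We give a short proof that a bounded function on $\ZZ/N\ZZ$, $N$ prime, with large $U^{s+1}$-norm correlates with a nilsequence of degree $s$. The bounds are quasipolynomial for every $s$. The argument rests on Freiman theory, the geometry of numbers and linear algebra, and needs neither equidistribution on nilmanifolds nor a theory of cocycles.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Main result}

The purpose of this paper is to give a short proof of the quantitative inverse theorem of Manners~\cite{manners}. Throughout, $N$ is a prime and $H=\ZZ/N\ZZ$.

\begin{definition}
  Let $G/\Gamma$ be a nilmanifold of degree $s$, dimension $D$ and complexity $M$. If $p\colon H\to G/\Gamma$ is a polynomial map and $F\colon G/\Gamma\to\CC$ is $K$-Lipschitz with $\|F\|_\infty\le1$, we call $F\circ p$ a \emph{one-bounded nilsequence} of degree $s$, dimension $D$, complexity $M$ and parameter $K$.
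\end{definition}

\begin{theorem}\label{thm:main}
  Let $s\ge1$, let $N>s$ be prime, let $0<\delta\le1$ and put $L=2+\log(1/\delta)$. Suppose that $f\colon H\to\CC$ satisfies $\|f\|_\infty\le1$ and $\|f\|_{U^{s+1}}\ge\delta$. Then
  \[
    \big|\EE_{x\in H}f(x)\overline{\psi(x)}\big|\ge\eps
  \]
  for some one-bounded nilsequence $\psi$ of degree $s$, dimension $D$, complexity $M$ and parameter $K$, where
  \[
    D\le L^{O_s(1)},\qquad M=O_s(1),\qquad \eps^{-1},K\le\exp\big(L^{O_s(1)}\big).
  \]
\end{theorem}

All the terms have the same meaning as in~\cite{manners}, and are recalled in Appendix~\ref{app:nil}. The main theorem of that paper has $D$ polynomial in $1/\delta$, and $\eps^{-1},K,M$ exponential (for $s\le3$) or doubly exponential (for $s\ge4$) in a power of $1/\delta$. It is therefore contained in Theorem~\ref{thm:main}.

The inverse theorem grew out of work of Gowers~\cite{gowers}. It is due to Green and Tao~\cite{gt-u3} for $s=2$, and to Green, Tao and Ziegler~\cite{gtz-u4,gtz} in general; Szegedy~\cite{szegedy} gave another proof using nilspaces. Manners obtained the first reasonable bounds for all $s$, by developing a theory of polynomial hierarchies and their cocycles. Quasipolynomial bounds follow from work of Sanders~\cite{sanders} for $s=2$, and were proved by Leng~\cite{leng-periodic} for $s=3$ and by Leng, Sah and Sawhney~\cite{lss} for all $s$, in the formulation for intervals. The last of these proofs follows~\cite{gtz}: it involves an induction on the degree and rank of nilcharacters, a symmetry argument, and Leng's equidistribution theorem for nilsequences~\cite{leng}.

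What is new here is the proof, which uses none of this machinery. Its external inputs are listed in Section~\ref{subsec:quoted}, and all are statements about sumsets or lattices. Nilmanifolds enter only at the very end, to put the answer into the required form.

Over $\mathbb{F}_p^n$, Peluse~\cite{peluse} has recently given a shorter proof of the $U^4$ inverse theorem, and Mili\'cevi\'c~\cite{milicevic} has obtained quasipolynomial bounds for all orders in high characteristic. Our argument does not apply in that setting.

\subsection{Approximate polynomials}

Like Manners, we derive the inverse theorem from a classification of functions whose derivatives often vanish.

\begin{definition}
  Let $A\subseteq H$. A function $\phi\colon A\to\RR^m$ is an \emph{approximate polynomial} of degree $k$ and parameter $\eta$ if, for at least a proportion $\eta$ of the pairs $(x,h)\in H\times H^{k+1}$, all the points $x+\omega\cdot h$ with $\omega\in\{0,1\}^{k+1}$ lie in $A$ and
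  \[
    \sum_{\omega}(-1)^{|\omega|}\phi(x+\omega\cdot h)=0 .
  \]
\end{definition}

The standard examples are expressions with nested fractional parts, such as $\{c\{\alpha x\}\{\beta x\}\}$. We keep track of the nesting by giving each bracket its own variable.

\begin{definition}\label{def:bracket}
  A \emph{bracket system} of degree $k$ and rank $D$ consists of variables $v_1,\dots,v_D$ and, for each $i$,
  \begin{itemize}
    \item a weight $w_i\in\{1,\dots,k\}$ and a frequency $\theta_i\in\ZN$;
    \item a real polynomial $P_i$ of weighted degree at most $w_i$, involving only variables of weight less than $w_i$.
  \end{itemize}
  For $x\in H$ we put
  \[
    \Omega_x=\big\{v\in\RR^D\colon v_i\equiv P_i(v)+\theta_ix \pmod 1\text{ for all }i\big\}.
  \]
  Solving the congruences in order of weight shows that $\Omega_x$ has exactly one point in each translate of $[0,1)^D$. Let $u(x)$ be its point in $[0,1)^D$. A \emph{bracket polynomial} of degree $k$ and rank $D$ is a function $x\mapsto Q(u(x))$, where $Q\colon\RR^D\to\RR^m$ is a polynomial of weighted degree at most $k$. In degree $0$ this means a constant.
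\end{definition}

\begin{theorem}\label{thm:approx}
  Let $k\ge0$, let $N>k$ be prime and let $L\ge2$. If $\phi\colon A\to\RR^m$ is an approximate polynomial of degree $k$ and parameter $e^{-L}$, then $\phi$ agrees with a bracket polynomial of degree $k$ and rank at most $L^{O_k(1)}$ on at least $\exp(-L^{O_k(1)})N$ points of $A$. The implied constants do not depend on $m$.
\end{theorem}

The idea of the proof is as follows. Differentiating $\phi$ a total of $k-1$ times, in directions governed by a single parameter $t$, leaves an approximately linear function of $x$. By Freiman theory, this often has the form
\[
  c(t)+\sum_i a_i(t)\{\alpha_i(t)x\}.
\]
Our main observation is that, after one change of basis, \emph{the coefficients $a_i$ and the frequencies $\alpha_i$ are themselves approximate polynomials in $t$, with degrees adding up to $k-1$}. Induction on $k$ then describes both. In this way the nested brackets are produced by the induction, and the only brackets we ever need to analyse are linear in $x$.

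Much of the surrounding framework is borrowed. The passage to real-valued approximate polynomials is from~\cite{manners}, as is the device (Lemma~\ref{lem:integrate} below) that undoes differentiation without a symmetry argument. The case $k=1$ of Theorem~\ref{thm:approx} is well known. The nearest relatives of our change of basis are the sunflower and linearization steps of~\cite{gtz-u4,gtz,leng-periodic,lss}, which use the commutator argument of Furstenberg and Weiss~\cite{fw} together with equidistribution theory. Further attributions accompany the individual lemmas.

\subsection{Limitations and bounds}

We use Sanders' quasipolynomial Bogolyubov--Ruzsa lemma, as~\cite{lss} does but~\cite{manners} does not. It matters because our pigeonhole arguments lose factors exponential in the number of frequencies. We make no effort to optimize the exponents.

Theorem~\ref{thm:approx} does not supersede the structure theorem for approximate polynomials in~\cite{manners}. That result has much larger dimension and complexity, but it gives agreement on a set of polynomial density and applies to $H^d$. Neither feature is needed for Theorem~\ref{thm:main}.

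\subsection{Structure of the paper}

Section~\ref{sec:linear} contains two lemmas about linear brackets. Theorem~\ref{thm:approx} is proved in Section~\ref{sec:structure}, the central step being Section~\ref{subsec:separate}, and Theorem~\ref{thm:main} is deduced in Section~\ref{sec:deduction}. The Cauchy--Schwarz computations are collected in Appendix~\ref{app:cs}, and the translation into the language of nilmanifolds is in Appendix~\ref{app:nil}.

\subsection{Notation and definitions}

We write $e(x)=\exp(2\pi ix)$, and $\{x\}\in[0,1)$ for the fractional part, taken coordinatewise for vectors. If $\xi\in\ZN$ and $x\in H$ then $\xi x$ is well defined modulo $1$, and we set $\widehat f(\xi)=\EE_xf(x)e(-\xi x)$. Averages are over $H$ unless otherwise indicated. We put
\[
  \partial_h\phi(x)=\phi(x)-\phi(x+h),\qquad \Delta_hf(x)=f(x)\overline{f(x+h)},
\]
and for $h\in H^k$ the same symbols denote the $k$-fold iterates. Thus $\|f\|_{U^k}^{2^k}=\EE_x\EE_{h\in H^k}\Delta_hf(x)$. For $\omega\in\{0,1\}^k$ we write $|\omega|=\sum_i\omega_i$.

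Implied constants may depend on the degree ($k$ or $s$) and on nothing else. Relative to the parameter $L\ge2$, a number is \emph{moderate} if its absolute value is at most $\exp(L^{O(1)})$, and \emph{large} if it is at least $\exp(-L^{O(1)})$. A vector is moderate if its entries are, and a subset of $H^j$ is \emph{dense} if its density is large. These notions are unaffected by replacing $L$ with $L^{O(1)}$, which we do a bounded number of times without comment. Three averaging arguments recur.
\begin{itemize}
  \item \emph{Pigeonholing.} A list of $L^{O(1)}$ moderate integers, depending on a point of a dense set, is constant on a dense subset.
  \item \emph{Passing to fibres.} A dense subset of $H^i\times H^j$ has dense fibres over a dense set of points of $H^j$.
  \item \emph{Restricting to a diagonal.} Given an average over $h\in H^j$, we substitute $h=r+t\one$, where $\one=(1,\dots,1)$, and fix $r\in H^j$ so that the average over $t\in H$ is at least as big. Since $x+\omega\cdot h=(x+|\omega|t)+\omega\cdot r$, all the vertices with $|\omega|=l$ then become functions of $x+lt$.
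\end{itemize}

\section{Linear brackets}\label{sec:linear}

We need two facts about functions of the form $c+a\{\alpha x\}$, where $\alpha$ is a vector of frequencies and $a$ is a matrix. The first is that they account for all approximate polynomials of degree one. The second is that such a function can be constant on a dense set only because of short integer relations among the frequencies.

\subsection{Quoted results}\label{subsec:quoted}

The first input combines the Balog--Szemer\'edi--Gowers theorem with the Pl\"unnecke--Ruzsa inequalities; see~\cite[\S\S2.5, 6.5]{tao-vu}.

\begin{theorem}\label{thm:bsg}
  Let $K\ge2$, and let $X$ be a finite non-empty subset of an abelian group containing at least $|X|^3/K$ solutions to $x_1+x_2=x_3+x_4$. Then some $X'\subseteq X$ has $|X'|\ge K^{-O(1)}|X|$ and $|3X'-2X'|\le K^{O(1)}|X'|$.
\end{theorem}

A \emph{proper coset progression} of dimension $d$ is a set $z_0+Z+\{\sum_{i=1}^dn_iz_i\colon 0\le n_i\le N_i\}$ of cardinality $|Z|\prod_i(N_i+1)$, where $Z$ is a finite subgroup and the $N_i$ are positive integers.

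\begin{theorem}[{Sanders~\cite[Theorem 1.1]{sanders}}]\label{thm:sanders}
  If $X$ is a finite non-empty subset of an abelian group and $|X+X|\le K|X|$, then $2X-2X$ contains a proper coset progression of dimension $O(\log^62K)$ and size at least $\exp(-O(\log^72K))|X|$.
\end{theorem}

Finally we use Minkowski's second theorem and Mahler's transference theorem, in the following forms; see~\cite[Chapter VIII]{cassels}.

\begin{theorem}\label{thm:lattice}
  Let $\Lambda$ be a lattice of full rank in a $d$-dimensional Euclidean space, and let $\Lambda^*$ be its dual.
  \begin{enumerate}
    \item There are $d$ linearly independent vectors in $\Lambda$ whose lengths have product at most $d^{d/2}\covol(\Lambda)$.
    \item If, for some norm, all non-zero vectors of $\Lambda$ have norm at least $\lambda$, then $\Lambda^*$ contains $d$ linearly independent vectors of dual norm at most $(d!)^2/\lambda$.
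  \end{enumerate}
\end{theorem}

\subsection{Approximately linear functions}

The following is a vector-valued form of a standard result; compare~\cite[Appendix C]{gtz-u4} and its quasipolynomial version in~\cite{lss}.

\begin{lemma}\label{lem:linear}
  Let $\phi\colon A\to\RR^m$ be an approximate polynomial of degree $1$ and parameter $e^{-L}$. Then there exist $d\le L^{O(1)}$, $\alpha\in(\ZN\cap[0,1))^d$, $c\in\RR^m$ and a real $m\times d$ matrix $a$, such that $\phi(x)=c+a\{\alpha x\}$ for a dense set of $x\in A$.
\end{lemma}
\begin{proof}
  The graph $X\subseteq H\times\RR^m$ of $\phi$ contains at least $e^{-L}N^3$ additive quadruples, so $e^{-L/3}N\le|X|\le N$. Take $X'$ from Theorem~\ref{thm:bsg} and then $\Pi\subseteq2X'-2X'$ from Theorem~\ref{thm:sanders}. The progression $\Pi$ has dimension $d\le L^{O(1)}$, and $|\Pi|/N$ is both large and moderate. The sum $\sum_z|X'\cap(z+\Pi)|=|X'||\Pi|$ has at most $|3X'-2X'|\le e^{O(L)}N$ non-zero terms. After translating $\Pi$, we may therefore assume that
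  \[
    A'=\{x\in A\colon(x,\phi(x))\in\Pi\}
  \]
  is dense. The finite subgroup $Z$ in $\Pi$ is either $H\times\{0\}$ or trivial. In the first case $\phi$ takes at most $|\Pi|/N$ values on $A'$, so it is constant on a dense set and we are done.

  In the second case there are a homomorphism $\pi\colon\ZZ^d\to H$, a linear map $\ell\colon\RR^d\to\RR^m$, constants $x_0,c_0$ and integer points $n(x)\in\prod_i[0,N_i]$ with
  \[
    x=x_0+\pi(n(x)),\qquad\phi(x)=c_0+\ell(n(x))\qquad(x\in A').
  \]
  Let $\Lambda=\ker\pi$ and $\|n\|=\max_i|n_i|/N_i$. If $n\in\Lambda$ is non-zero, the points $n(x)+jn$ with $x\in A'$ and $0\le j\le1/\|n\|$ are distinct and lie in $\prod_i[-N_i,2N_i]$. Hence $|A'|/\|n\|\le3^d|\Pi|$, and so $\|n\|$ is large.

  By Theorem~\ref{thm:lattice}(ii) there are linearly independent $\xi_1,\dots,\xi_d\in\Lambda^*$ of moderate dual norm. The map $n\mapsto\xi_i\cdot n\bmod1$ on $\ZZ^d$ factors through $\pi$, so it equals $n\mapsto\alpha_i\pi(n)$ for some $\alpha_i\in\ZN\cap[0,1)$. Thus
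  \[
    \xi_i\cdot n(x)-\{\alpha_ix\}+\{\alpha_ix_0\}
  \]
  is a moderate integer for each $i$ and each $x\in A'$. By pigeonholing, these $d$ integers are constant on a dense set. On that set $n(x)$, and hence $\phi(x)$, is an affine function of $\{\alpha x\}$.
\end{proof}

\subsection{Identities between linear brackets}

The next lemma can be viewed as an exact counterpart of the bracket polynomial lemmas of Green and Tao~\cite{gt-orbits} and Leng~\cite{leng-periodic}. Because its hypothesis is an equation in $\RR$, rather than an approximation modulo $1$, a volume count is enough to prove it.

\begin{lemma}\label{lem:relations}
  Let $\alpha\in(\ZN)^n$ and $\gamma\in\RR^n$, and let $Y\subseteq H$ have density $\eta>0$. Then the space
  \[
    U=\big\{a\in\RR^n\colon y\mapsto a\cdot\{\alpha y+\gamma\}\text{ is constant on }Y\big\}
  \]
  has a basis of vectors $\rho\in\ZZ^n$ with $\rho\cdot\alpha\in\ZZ$ and $\|\rho\|_2\le(2n)^{2n}/\eta$.
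\end{lemma}
\begin{proof}
  If $\alpha\in\ZZ^n$, take the standard basis. Otherwise $\Lambda=\ZZ^n+\ZZ\alpha$ has covolume $1/N$, and $\Lambda^*=\{\rho\in\ZZ^n\colon\rho\cdot\alpha\in\ZZ\}$. Fix $y_0\in Y$. The differences
  \[
    \{\alpha y+\gamma\}-\{\alpha y_0+\gamma\}\qquad(y\in Y)
  \]
  are $\eta N$ distinct points of $\Lambda$ of length at most $\sqrt n$, and they span $W=U^\perp$. A basis of $W$ chosen among them spans a parallelepiped containing a fundamental domain for $\Lambda\cap W$. The translates of this domain by the $\eta N$ differences are disjoint, and lie in a ball of radius $2n^{3/2}$ in $W$. Hence $\covol(\Lambda\cap W)\le(4n^{3/2})^n/(\eta N)$.

  The lattice $\Lambda^*\cap U$ is dual to the orthogonal projection of $\Lambda$ onto $U$, so it has full rank in $U$ and
  \[
    \covol(\Lambda^*\cap U)=\frac{\covol(\Lambda\cap W)}{\covol(\Lambda)}\le\frac{(4n^{3/2})^n}{\eta}.
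  \]
  Its non-zero vectors have length at least $1$, so Theorem~\ref{thm:lattice}(i) finishes the proof.
\end{proof}

\section{From approximate polynomials to bracket polynomials}\label{sec:structure}

\subsection{Outline of the argument}

The step from degree $k-1$ to degree $k$ in Theorem~\ref{thm:approx} has three parts. We differentiate and apply Lemma~\ref{lem:linear}; we determine how the resulting coefficients and frequencies depend on $t$; and we integrate back. The middle part is the following.

\begin{proposition}\label{prop:separate}
  Let $2\le k<N$, and assume Theorem~\ref{thm:approx} in all degrees less than $k$. Let $d\le L^{O(1)}$, and suppose that
  \begin{equation}\label{eq:family}
    \sum_{l=0}^{k-1}g_l(x+lt)=c(t)+a(t)\{\alpha(t)x\}
  \end{equation}
  for all $(x,t)$ in a dense set $E\subseteq H^2$, where $g_l,c\colon H\to\RR^m$, $a\colon H\to\RR^{m\times d}$ and $\alpha\colon H\to(\ZN\cap[0,1))^d$ are arbitrary functions. Then on some dense set $E'\subseteq E$ we have
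  \begin{equation}\label{eq:separated}
    \sum_{l=0}^{k-1}g_l(x+lt)=c'(t)+\sum_ib_i(t)\{\beta_i(t)x\},
  \end{equation}
  where $c'\colon H\to\RR^m$ is some function, the last sum has at most $d$ terms, and:
  \begin{enumerate}
    \item $b_i\colon H\to\RR^m$ and $\beta_i\colon H\to\RR$ are bracket polynomials of rank at most $L^{O(1)}$ and of degrees $j_i$ and $k-1-j_i$, for some $0\le j_i\le k-1$;
    \item $\beta_i(t)\in\ZN$ whenever $(x,t)\in E'$.
  \end{enumerate}
\end{proposition}

For instance, when $k=2$ each term has either a constant coefficient and a linear frequency, or a linear coefficient and a constant frequency. These are the shapes that arise on differentiating $\{\theta x^2\}$ and $\{\theta x\}\{\theta'x\}$ respectively.

\begin{remark}\label{rem:closure}
  We will use three closure properties of bracket polynomials.
  \begin{enumerate}
    \item Placing two bracket systems side by side shows that sums and products of bracket polynomials are bracket polynomials. Ranks add, and degrees behave as for ordinary polynomials.
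    \item A substitution $x\mapsto ax+b$ with $a,b\in\ZZ$ preserves degree and rank: replace $\theta_i$ by $a\theta_i$ and $P_i$ by $P_i+b\theta_i$.
    \item Let $\beta=Q\circ u$ be real-valued of degree $j$ and rank $D$, with $\beta\in\ZN$ if $j=0$, and let $r\in H$. Then $t\mapsto\{N\beta(t)\{(t+r)/N\}\}$ is a bracket polynomial of degree $j+1$ and rank at most $D+2$. Indeed, for $j=0$ it is $\{\beta t+\beta r\}$. For $j\ge1$, adjoin a variable $v'\equiv(t+r)/N$ of weight $1$ and a variable $v''\equiv NQ(v)v'$ of weight $j+1$.
  \end{enumerate}
\end{remark}

\subsection{Differentiating and integrating by Cauchy--Schwarz}\label{subsec:cs}

We state two inequalities, each with a consequence for exact equations. The inequalities themselves are used in Section~\ref{sec:deduction}, and all four statements are proved in Appendix~\ref{app:cs}.

The first is the usual generalized von Neumann inequality. Given a set $I$ of $k\ge1$ integers, $x,t\in H$, $h\in H^I$ and $\omega\in\{0,1\}^I$, write
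\[
  z_\omega=\Big(x-\sum_{l\in I}l\omega_lh_l,\ t+\omega\cdot h\Big)\in H^2,
\]
and let $\cC$ denote complex conjugation.

\begin{lemma}\label{lem:gvn}
  For any $F\colon H^2\to\CC$ and any one-bounded $f_l\colon H\to\CC$,
  \[
    \Big|\EE_{x,t}F(x,t)\prod_{l\in I}f_l(x+lt)\Big|^{2^k}\le\EE_{x,t}\,\EE_{h\in H^I}\prod_\omega\cC^{|\omega|}F(z_\omega).
  \]
\end{lemma}

\begin{corollary}\label{cor:gvn}
  Let $E\subseteq H^2$ have density $\eta$, and suppose that $\Phi(x,t)=\sum_{l\in I}g_l(x+lt)$ on $E$, where $g_l\colon H\to\RR^m$.
  \begin{enumerate}
    \item For at least a proportion $\eta^{2^k}$ of the triples $(x,t,h)$, all the $z_\omega$ lie in $E$ and $\sum_\omega(-1)^{|\omega|}\Phi(z_\omega)=0$.
    \item If moreover $I\subseteq\{1,\dots,N-1\}$, $E\subseteq A\times H$ and $\Phi(x,t)=\phi(x)$ for some $\phi\colon A\to\RR^m$, then $\phi$ is an approximate polynomial of degree $k-1$ and parameter $\eta^{2^k}$.
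  \end{enumerate}
\end{corollary}

The second inequality is an averaged form of the sampling argument of Manners~\cite[\S5.5]{manners}. Let $1\le k<N$ and $J=(k!)^{k-1}$. Division by $k!$ takes place in $H$.

\begin{lemma}\label{lem:integrate}
  Let $f,g,f_1,\dots,f_k\colon H\to\CC$ be one-bounded, and for $r\in H^J$ put $g^{(r)}(x)=\prod_{j=1}^Jg(r_j-x/k!)$. Then
  \[
    \Big|\EE_{x,t}f(x)\overline{g(t)}\prod_{l=1}^kf_l(x+lt)\Big|^{2^kJ}\le\EE_{r\in H^J}\big\|f\,\overline{g^{(r)}}\big\|_{U^k}^{2^k}.
  \]
\end{lemma}

\begin{corollary}\label{cor:integrate}
  Let $\phi\colon A\to\RR^m$ and $B,g_1,\dots,g_k\colon H\to\RR^m$. Suppose that
  \[
    \phi(x)+\sum_{l=1}^kg_l(x+lt)=B(t)
  \]
  for $\eta N^2$ pairs $(x,t)\in A\times H$. Then for some $r\in H^J$, the function $\phi(x)-\sum_{j=1}^JB(r_j-x/k!)$ on $A$ is an approximate polynomial of degree $k-1$ and parameter $\eta^{2^kJ}$.
\end{corollary}

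\subsection{The induction on the degree}

\begin{proof}[Proof of Theorem~\ref{thm:approx} assuming Proposition~\ref{prop:separate}]
  If $k=0$ then $\phi(x)=\phi(y)$ for at least $e^{-L}N^2$ pairs $x,y\in A$, so $\phi$ takes some value at least $e^{-L}N$ times. The case $k=1$ is Lemma~\ref{lem:linear}. Let $k\ge2$, and assume the theorem in smaller degrees.

  Extend $\phi$ by zero to $H$. In the count of cubes defining an approximate polynomial, restrict $(h_1,\dots,h_{k-1})$ to a diagonal $r+t\one$. Passing to fibres, we find a dense set of $t$ for which the function
  \[
    x\mapsto\partial_{r+t\one}\phi(x)=\sum_{l=0}^{k-1}g_l(x+lt)\qquad(x\in A)
  \]
  is an approximate polynomial of degree $1$ with large parameter. Here $g_l(x)=(-1)^l\sum_{|\omega|=l}\phi(x+\omega\cdot r)$, so that $g_0=\phi$. Apply Lemma~\ref{lem:linear} for each such $t$, padding with zeros to make $d$ independent of $t$. This gives~\eqref{eq:family} on a dense set $E\subseteq A\times H$, and hence~\eqref{eq:separated} on a dense set $E'\subseteq E$.

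  To remove $c'(t)$ we differentiate once more. By Cauchy--Schwarz, a dense set of triples $(x,y,t)$ has both $(x,t)$ and $(x+y,t)$ in $E'$. For these triples $\beta_i(t)\in\ZN$, so
  \[
    \{\beta_i(t)x\}-\{\beta_i(t)(x+y)\}=\eps_i-\big\{N\beta_i(t)\{y/N\}\big\},\qquad\eps_i\in\{0,1\}.
  \]
  Pigeonhole the $\eps_i$, and restrict $y$ to a diagonal $y=t+r'$. Subtracting the two instances of~\eqref{eq:separated} gives, for a dense set of $(x,t)\in A\times H$,
  \[
    \phi(x)+\sum_{l=1}^kg_l'(x+lt)=B(t):=\sum_ib_i(t)\Big(\eps_i-\big\{N\beta_i(t)\{(t+r')/N\}\big\}\Big),
  \]
  where $g'_l(x)=g_l(x)-g_{l-1}(x+r')$ and $g_k=0$.

  By Remark~\ref{rem:closure}, $B$ is a bracket polynomial of degree $k$ and rank at most $L^{O(1)}$, since its $i$-th term has degree $j_i+(k-j_i)$. By the same remark and Corollary~\ref{cor:integrate}, there is another such bracket polynomial $B'$ for which $\phi-B'$ is an approximate polynomial on $A$ of degree $k-1$, with large parameter. Applying the inductive hypothesis to $\phi-B'$ completes the proof.
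\end{proof}

\subsection{Separating coefficients from frequencies}\label{subsec:separate}

It remains to prove Proposition~\ref{prop:separate}. Lemma~\ref{lem:relations} will give a single subspace $U$ such that, on many cubes, the coefficients lie in $U$ while the frequencies lie in a coset of $U^\perp$. The bigger $U$ is, the less we know about the former and the more we know about the latter. Filtering $U$ by the levels $|\omega|$ of the cube turns this trade-off into a statement about degrees.

\begin{proof}[Proof of Proposition~\ref{prop:separate}]
  \textbf{A common space of relations.}
  Apply Corollary~\ref{cor:gvn}(i) to~\eqref{eq:family}, with $I=\{0,\dots,k-1\}$, and pass to fibres. Write $t_\omega=t+\omega\cdot h$. We get a dense set $S\subseteq H\times H^k$ such that, for each $(t,h)\in S$, a dense set of $x$ satisfies $(x,t)\in E$ and
  \[
    \sum_\omega(-1)^{|\omega|}a(t_\omega)\{\alpha(t_\omega)x+\gamma_\omega\}=-\sum_\omega(-1)^{|\omega|}c(t_\omega).
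  \]
  Neither the shifts $\gamma_\omega\in\RR^d$ nor the right-hand side depend on $x$.

  We apply Lemma~\ref{lem:relations} with $n=2^kd$, writing vectors of $\RR^n$ in blocks as $\rho=(\rho_\omega)_\omega$ with $\rho_\omega\in\RR^d$. It gives a set $\cR$ of at most $n$ moderate integer vectors, with real span $U$, such that
  \begin{gather}
    \text{every row of the $m\times n$ matrix }\big((-1)^{|\omega|}a(t_\omega)\big)_\omega\text{ lies in }U,\label{eq:coeffs}\\
    \nu(\rho):=\sum_\omega\rho_\omega\cdot\alpha(t_\omega)\in\ZZ\quad\text{for every }\rho\in\cR.\label{eq:freqs}
  \end{gather}
  The integers $\nu(\rho)$ are moderate, because $\alpha$ takes values in $[0,1)^d$. By pigeonholing we may shrink $S$ so that $\cR$ and $\nu$ are the same for all $(t,h)\in S$. Extend $\nu$ linearly to $U$. Passing to fibres, choose a dense set $T\subseteq H$ such that each $t\in T$ has $(t,h)\in S$ for a dense set of $h$. In particular, each $t\in T$ has $(x,t)\in E$ for a dense set of $x$.

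  \smallskip\noindent\textbf{The change of basis.}
  For $0\le j\le k$ define
  \[
    U_j=\{\rho\in U\colon\rho_\omega=0\text{ whenever }1\le|\omega|\le j\},\qquad V_j=\{\rho_0\colon\rho\in U_j\},
  \]
  where $\rho_0$ is the block at $\omega=0$. Put $V_{-1}=\RR^d$, so that
  \[
    V_k\subseteq V_{k-1}\subseteq\dots\subseteq V_0\subseteq V_{-1}.
  \]
  In terms of the basis $\cR$, the space $U_j$ is cut out by at most $n$ linear equations with moderate integer coefficients. By Cramer's rule, it is spanned by integer combinations of $\cR$ with moderate coefficients.

  Choose a basis of $V_k$, extend it to a basis of $V_{k-1}$, and so on, using at stage $j\ge0$ the blocks $\rho_0$ of these spanning vectors of $U_j$, and at stage $-1$ the standard basis vectors. The result is a basis $q_1,\dots,q_d$ of $\RR^d$ consisting of moderate integer vectors. Let $j_i$ be the stage at which $q_i$ was chosen, and let $q_1^*,\dots,q_d^*$ be the dual basis. Define
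  \[
    b_i(t)=a(t)q_i^*\in\RR^m,\qquad\beta_i(t)=q_i\cdot\alpha(t)\in\ZN .
  \]
  Since $q_i\cdot\{\alpha(t)x\}\equiv\beta_i(t)x\pmod1$, we have
  \begin{equation}\label{eq:new-basis}
    a(t)\{\alpha(t)x\}=\sum_{i=1}^db_i(t)\big(q_i\cdot\{\alpha(t)x\}\big)=\sum_{i=1}^db_i(t)\big(\{\beta_i(t)x\}+n_i(x,t)\big)
  \end{equation}
  for some moderate integers $n_i(x,t)$.

  \smallskip\noindent\textbf{The two complementary relations.}
  Suppose that $j_i\le k-1$. Then $q_i^*$ is orthogonal to $V_{j_i+1}$, so the functional $\rho\mapsto q_i^*\cdot\rho_0$ on $U$ vanishes on $U_{j_i+1}$. It is therefore a linear function of the blocks $\rho_\omega$ with $1\le|\omega|\le j_i+1$. Applying this to each of the rows in~\eqref{eq:coeffs}, we obtain functions $b_{i,\omega}\colon H\to\RR^m$ such that
  \begin{equation}\label{eq:b}
    b_i(t)=\sum_{1\le|\omega|\le j_i+1}b_{i,\omega}(t_\omega)\qquad\text{for all }(t,h)\in S.
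  \end{equation}
  Suppose next that $j_i\ge0$. Then $q_i=\rho_0$ for some integer combination $\rho$ of $\cR$ lying in $U_{j_i}$, and~\eqref{eq:freqs} gives
  \begin{equation}\label{eq:beta}
    \beta_i(t)=\nu(\rho)-\sum_{j_i+1\le|\omega|\le k}\rho_\omega\cdot\alpha(t_\omega)\qquad\text{for all }(t,h)\in S.
  \end{equation}
  In the two extreme cases a sum is empty: on $T$ we have $b_i=0$ if $j_i=-1$, and $\beta_i\in\ZZ$ if $j_i=k$. In either case $b_i(t)\{\beta_i(t)x\}=0$ for all $t\in T$ and $x\in H$.

  \smallskip\noindent\textbf{Applying the inductive hypothesis.}
  For $0\le j\le k-1$, form the vector-valued functions $b^{(j)}=(b_i)_{i\colon j_i=j}$ and $\beta^{(j)}=(\beta_i)_{i\colon j_i=j}$. Let $T'\subseteq T$ be any dense set. By the choice of $T$, the pairs $(t,h)\in S$ with $t\in T'$ form a dense set. Restrict $h$ to a diagonal $r+y\one$. Then~\eqref{eq:b} and~\eqref{eq:beta} give functions $G_l,G_l'$ such that
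  \[
    b^{(j)}(t)=\sum_{l=1}^{j+1}G_l(t+ly),\qquad\beta^{(j)}(t)=\sum_{l=j+1}^{k}G'_l(t+ly)
  \]
  for a dense set of $(t,y)\in T'\times H$. The sums have $j+1$ and $k-j$ terms. By Corollary~\ref{cor:gvn}(ii), the restrictions of $b^{(j)}$ and $\beta^{(j)}$ to $T'$ are approximate polynomials of degrees $j$ and $k-1-j$ respectively, with large parameters.

  These degrees are less than $k$. We may therefore apply Theorem~\ref{thm:approx} to the functions $b^{(j)},\beta^{(j)}$ one after another, starting from $T'=T$ and each time replacing $T'$ by the dense set of agreement. There are at most $2k$ applications; this is the reason for allowing vector values in the theorem. We end with a dense set $T'\subseteq T$ on which, for every $i$ with $0\le j_i\le k-1$, the functions $b_i$ and $\beta_i$ agree with bracket polynomials as in (i).

  Finally, $E\cap(H\times T')$ is dense. Pigeonhole to find a dense subset $E'$ of it on which each $n_i(x,t)$ is a constant $n_i$. Then~\eqref{eq:family} and~\eqref{eq:new-basis} give~\eqref{eq:separated} on $E'$, with $c'=c+\sum_{i=1}^dn_ib_i$.
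\end{proof}

\section{Deduction of the inverse theorem}\label{sec:deduction}

The deduction follows the same pattern as the proof of Theorem~\ref{thm:approx}, with Fourier analysis taking the place of Lemma~\ref{lem:linear}. Its outline is that of~\cite[\S5]{manners}. Restricting to a diagonal at the outset shortens it, since the frequencies we have to classify then depend on only one variable.

\subsection{Smoothing the brackets}

Fractional parts are discontinuous. To end up with a Lipschitz function, we sum over $\Omega_x$ against a cutoff instead of selecting the single point $u(x)$.

\begin{definition}
  A \emph{bracket sum} of degree $s$ and rank $D\ge1$ is a function
  \[
    \psi(x)=\sum_{v\in\Omega_x}\chi(v),
  \]
  where $\Omega_x$ comes from a bracket system of degree $s$ and rank $D$, and $\chi\colon\RR^D\to\CC$ vanishes outside $(-2,2)^D$, satisfies $|\chi|\le4^{-D}$, and is $1$-Lipschitz for the $\ell^1$-norm.
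\end{definition}

The sum has at most $4^D$ non-zero terms, so $\psi$ is one-bounded. As in Remark~\ref{rem:closure}, affine substitutions preserve the degree and rank of a bracket sum. A product of two bracket sums of degree $s$ is another one, with the ranks adding: take the tensor product of the cutoffs.

\begin{proposition}\label{prop:inverse}
  Under the hypotheses of Theorem~\ref{thm:main}, there is a bracket sum $\psi$ of degree $s$ and rank at most $L^{O(1)}$ such that $|\EE_xf(x)\overline{\psi(x)}|$ is large.
\end{proposition}

\begin{lemma}\label{lem:nil}
  A bracket sum of degree $s$ and rank $D$ is a one-bounded nilsequence of degree $s$, dimension at most $(D+1)^s$, complexity $O_s(1)$ and parameter $\exp(O_s(D))$.
\end{lemma}

Theorem~\ref{thm:main} is immediate from these two statements. The lemma is proved in Appendix~\ref{app:nil}.

\subsection{Correlation of \texorpdfstring{$f$}{f} with a bracket sum}

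We build our cutoffs from the tent function $\tau(v)=\max(0,1-|v|)$, whose integer translates sum to $1$. Each of $\frac14\tau(v)$, $\frac14\tau(v/2)$ and $\frac18\tau(v)e(v)$ is an admissible cutoff in one variable, and for $\lambda\in\RR$ we have
\begin{equation}\label{eq:phase}
  e(\lambda)=\sum_{v\in\ZZ+\lambda}\tau(v)e(v).
\end{equation}
We also need Fej\'er's identity, which follows by expanding the square: for $F\colon H\to\CC$ and $\lambda\in\RR$,
\begin{equation}\label{eq:fejer}
  \EE_{x,y}\,\Delta_yF(x)\sum_{v\in\ZZ+y/N}\tau(v)e(N\lambda v)=\EE_x\Big|\frac1N\sum_{n=1}^NF(x+n)e(-\lambda n)\Big|^2 .
\end{equation}
This quantity is non-negative for every real $\lambda$, and equals $|\widehat F(\lambda)|^2$ when $\lambda\in\ZN$.

\begin{proof}[Proof of Proposition~\ref{prop:inverse}]
  For one-bounded $F$, Parseval's identity gives
  \[
    \|F\|_{U^2}^4=\sum_\xi|\widehat F(\xi)|^4\le\max_\xi|\widehat F(\xi)|^2 .
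  \]
  By~\eqref{eq:phase}, $\frac18e(\xi x)$ is a bracket sum of degree $1$ and rank $1$, so this settles the case $s=1$. Let $s\ge2$, and argue by induction.

  \smallskip\noindent\textbf{Finding an approximate polynomial.}
  In the identity $\|f\|_{U^{s+1}}^{2^{s+1}}=\EE_{h\in H^{s-1}}\|\Delta_hf\|_{U^2}^4$, restrict $h$ to a diagonal $r+t\one$. Then $\EE_t\|F_t\|_{U^2}^4$ is large, where
  \[
    F_t(x)=\Delta_{r+t\one}f(x)=\prod_{l=0}^{s-1}f_l(x+lt)
  \]
  for certain one-bounded $f_l$ with $f_0=f$. So there are a dense set $A\subseteq H$ and a function $\xi\colon A\to\ZN\cap[0,1)$ with $|\widehat{F_t}(\xi(t))|$ large for all $t\in A$. By pigeonholing, we may assume that the values of $\xi$ lie in an interval of length $2^{-s}$. Now
  \[
    \EE_t1_A(t)|\widehat{F_t}(\xi(t))|^2=\EE_y\,\EE_{x,t}\,1_A(t)e(\xi(t)y)\prod_{l=0}^{s-1}(\Delta_yf_l)(x+lt)
  \]
  is large. By Lemma~\ref{lem:gvn} and H\"older's inequality, so is $\EE_y\|1_Ae(y\xi)\|_{U^s}^{2^s}$. This is the proportion of $s$-dimensional cubes that lie in $A$ and on which the alternating sum of $\xi$ is an integer. That sum has absolute value at most $1/2$, so the integer is zero. Hence $\xi$ is an approximate polynomial of degree $s-1$ with large parameter.

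  By Theorem~\ref{thm:approx}, $\xi(t)=Q(u(t))$ on a dense set $A'\subseteq A$, for a bracket system of degree $s-1$ and rank $D\le L^{O(1)}$ and a polynomial $Q$ of weighted degree at most $s-1$.

  \smallskip\noindent\textbf{Passing to a bracket sum.}
  Let $\chi_0(v)=\prod_{i=1}^D\frac14\tau(v_i/2)$, which is non-negative and is at least $8^{-D}$ on $[0,1)^D$. Put
  \[
    W(t,y)=\sum_{v\in\Omega_t}\chi_0(v)\sum_{v'\in\ZZ+y/N}\tau(v')e(NQ(v)v').
  \]
  By~\eqref{eq:fejer}, every pair $(t,v)$ contributes a non-negative amount to $\EE_{t,x,y}\Delta_yF_t(x)W(t,y)$. Keeping only those with $t\in A'$ and $v=u(t)$, we find that
  \[
    \EE_{t,x,y}\,\Delta_yF_t(x)W(t,y)\ge8^{-D}\,\EE_t1_{A'}(t)|\widehat{F_t}(\xi(t))|^2,
  \]
  which is large. Restrict $y$ to a diagonal $y=t+r'$, and set $g(t)=\frac1{32}\overline{W(t,t+r')}$. Then
  \begin{equation}\label{eq:correlation}
    \Big|\EE_{x,t}f(x)\overline{g(t)}\prod_{l=1}^sf'_l(x+lt)\Big|\quad\text{is large,}
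  \end{equation}
  where $f_l'(x)=f_l(x)\overline{f_{l-1}(x+r')}$ and $f_s=1$. By~\eqref{eq:phase},
  \[
    g(t)=\sum_{v\in\Omega_t}\ \sum_{v'\in\ZZ+(t+r')/N}\ \sum_{v''\in\ZZ-NQ(v)v'}\chi_0(v)\cdot\tfrac14\tau(v')\cdot\tfrac18\tau(v'')e(v'').
  \]
  Give $v'$ weight $1$ and $v''$ weight $s$. As $s\ge2$, the polynomial $-NQ(v)v'$ involves only variables of weight less than $s$. So $g$ is a bracket sum of degree $s$ and rank $D+2$.

  \smallskip\noindent\textbf{Integrating.}
  Apply Lemma~\ref{lem:integrate} to~\eqref{eq:correlation}. It gives a product $\psi_1$ of $O(1)$ affine substitutions of $g$ such that $\|f\overline{\psi_1}\|_{U^s}$ is large. By induction, $f\overline{\psi_1}$ has large correlation with a bracket sum $\psi_2$ of degree $s-1$ and rank at most $L^{O(1)}$. We take $\psi=\psi_1\psi_2$.
\end{proof}

\appendix
\counterwithout{lemma}{subsection}
\counterwithin{lemma}{section}

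\section{Cauchy--Schwarz arguments}\label{app:cs}

Here we prove the statements of Section~\ref{subsec:cs}.

\begin{proof}[Proof of Lemma~\ref{lem:gvn}]
  Pick $l\in I$, and let $F'(x,t)$ be the product of all the factors other than $f_l(x+lt)$. The latter is unchanged when $(x,t)$ is shifted by $(-lh_l,h_l)$, so Cauchy--Schwarz gives
  \[
    \big|\EE_{x,t}F'(x,t)f_l(x+lt)\big|^2\le\EE_{h_l}\,\EE_{x,t}F'(x,t)\overline{F'(x-lh_l,t+h_l)} .
  \]
  For $k=1$ this is the claim. For $k>1$ the inner average has the original form with $I\setminus\{l\}$ in place of $I$, and we conclude by induction and H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gvn}]
  Lemma~\ref{lem:gvn} with $F=1_E$ and $f_l=1$ gives the required number of triples with all $z_\omega\in E$. For any such triple the alternating sum vanishes, because the value of $(x,t)\mapsto g_l(x+lt)$ at $z_\omega$ does not depend on $\omega_l$. For (ii), note that the first coordinates of the $z_\omega$ form a cube with sides $-lh_l$, and that this cube is uniformly distributed because each $l$ is invertible in $H$.
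\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:integrate}]
  Let $\eta$ be the absolute value of the average on the left, and write $S_f(h)=\EE_x\Delta_hf(x)$ for $h\in H^k$. Lemma~\ref{lem:gvn} gives
  \begin{equation}\label{eq:multipliers}
    \eta^{2^k}\le\EE_{h\in H^k}S_f(-h_1,-2h_2,\dots,-kh_k)\overline{S_g(h)} .
  \end{equation}
  We wish to make the multipliers equal. Call a function on $H$ \emph{positive definite} if its Fourier coefficients are non-negative. If $p,q$ are one-bounded and positive definite, and $n\ge1$ is an integer, then
  \begin{align*}
    \EE_y\,p(ny)q(y)^n=\sum_\xi\widehat p(\xi)\widehat{q^n}(-n\xi)&\ge\sum_\xi\widehat p(\xi)\widehat q(-\xi)^n\\
    &\ge\Big(\sum_\xi\widehat p(\xi)\widehat q(-\xi)\Big)^n=\big(\EE_y\,p(y)q(y)\big)^n .
  \end{align*}
  The first inequality keeps one term of a convolution. The second is Jensen's inequality, using $\sum_\xi\widehat p(\xi)=p(0)\le1$. Note also that $\EE_y\,p(y)q(y)\ge0$.

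  In any one variable, with the others fixed, $S_f$ and $S_g$ are autocorrelations and so are positive definite. The same is then true of their conjugates, powers and dilates. Consider an average
  \[
    \EE_{h\in H^k}S_f(a_1h_1,\dots,a_kh_k)\overline{S_g(h)}^{\,j}.
  \]
  Applying the last inequality in $h_l$, and Jensen's inequality in the other variables, shows that multiplying both $a_l$ and $j$ by $n$ yields at least the $n$-th power of this average. Do this in~\eqref{eq:multipliers} for each $l$, with $n=k!/l$. These values of $n$ have product $J$, so
  \[
    \eta^{2^kJ}\le\EE_{h\in H^k}S_f(-k!\,h)\overline{S_g(h)}^{\,J}=\EE_{h\in H^k}S_f(h)\overline{S_g(-h/k!)}^{\,J}.
  \]
  Finally, $\EE_{r\in H^J}\Delta_hg^{(r)}(x)=S_g(-h/k!)^J$ for every $x$. The right-hand side therefore equals $\EE_{r\in H^J}\|f\overline{g^{(r)}}\|_{U^k}^{2^k}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:integrate}]
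  The values of $\phi$, $B$ and the $g_l$ generate a free abelian group of finite rank. Let $\zeta$ be a Haar-random character of this group, so that $\EE_\zeta\zeta(z)$ is $1$ if $z=0$ and $0$ otherwise. Apply Lemma~\ref{lem:integrate} with $f=1_A\cdot(\zeta\circ\phi)$, $g=\zeta\circ B$ and $f_l=\zeta\circ g_l$, and average over $\zeta$. By H\"older's inequality the left-hand side becomes at least $\eta^{2^kJ}$. The right-hand side becomes the average over $r$ of the proportion of $k$-dimensional cubes that lie in $A$ and on which $\phi(x)-\sum_jB(r_j-x/k!)$ has vanishing alternating sum. Choose the best $r$.
\end{proof}

\section{Bracket sums as nilsequences}\label{app:nil}

That bracket expressions can be realized on nilmanifolds goes back to Bergelson and Leibman~\cite{bl}. We verify directly the quantitative form that we need, using the familiar groups of triangular polynomial maps. Splitting off an integral factor, conjugating by it, and summing a cutoff over the lattice are all modelled on~\cite[\S\S4.2, 5.4]{manners}.

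\subsection{Nilmanifolds and complexity}

Our conventions are those of~\cite[Appendix C]{manners}. A \emph{nilmanifold} $G/\Gamma$ of degree $s$, dimension $n$ and complexity $M$ is specified by a Lie group $G$, closed subgroups $G=G_0=G_1\supseteq\dots\supseteq G_{s+1}=\{1\}$ with $[G_i,G_j]\subseteq G_{i+j}$, and one-parameter subgroups $\gamma_1^a,\dots,\gamma_n^a$, subject to three conditions:
\begin{enumerate}
  \item the map $(a_1,\dots,a_n)\mapsto\gamma_1^{a_1}\cdots\gamma_n^{a_n}$ is a homeomorphism $\RR^n\to G$, which provides coordinates on $G$;
  \item each $G_j$ is defined by the vanishing of an initial segment of the coordinates;
  \item the coordinates of each $[\gamma_i^1,\gamma_j^1]$ are integers of size at most $M$.
\end{enumerate}
The subgroup $\Gamma$ consists of the points with integer coordinates. The distance between $h,h'\in G$ is the infimum of $\sum_r|a_r|$ over all words $\gamma_{i_1}^{a_1}\gamma_{i_2}^{a_2}\cdots$ equal to $h'h^{-1}$, and $G/\Gamma$ has the quotient metric.

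A \emph{Host--Kra cube} is a pointwise product of maps $\{0,1\}^k\to G$, each of which is equal to a fixed element of some $G_j$ on a face of codimension at most $j$, and to $1$ elsewhere. A map $p\colon H\to G/\Gamma$ is \emph{polynomial} if every configuration $\omega\mapsto p(x+\omega\cdot h)$ is the image of a Host--Kra cube. In particular, if $g\in G$ and $g^N\in\Gamma$, then $p(x)=g^x\Gamma$ is well defined on $H$ and is polynomial, since $\omega\mapsto g^x\prod_i(g^{h_i})^{\omega_i}$ is a Host--Kra cube for all integers $x,h_i$.

\subsection{Triangular maps}

\begin{proof}[Proof of Lemma~\ref{lem:nil}]
  Let $w_i,\theta_i,P_i$ and $\chi$ be the data of the bracket sum $\psi$. All degrees below are weighted.

  \smallskip\noindent\textbf{The group.}
  Let $\cT$ consist of the maps $T\colon\RR^D\to\RR^D$ of the form $(Tv)_i=v_i+Q_i(v)$, where $Q_i$ is a polynomial of degree at most $w_i$ in the variables of weight less than $w_i$. Back-substitution shows that $\cT$ is a group under composition, and that the maps with integer coefficients form a subgroup $\cT(\ZZ)$, which preserves $\ZZ^D$. As in Definition~\ref{def:bracket}, each set $T\ZZ^D$ has at most $4^D$ points in $(-2,2)^D$.

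  For $j\ge1$, let $G_j$ consist of those $T$ with $\deg Q_i\le w_i-j$ for all $i$, a polynomial of negative degree being zero. Equivalently, if $T^*$ is the operator $Q\mapsto Q\circ T$ on polynomials, then $T^*-1$ lowers degrees by at least $j$. It follows that $G_j$ is a normal subgroup of $\cT$, and the operator identity
  \[
    A^{-1}B^{-1}AB-1=A^{-1}B^{-1}\big((A-1)(B-1)-(B-1)(A-1)\big)
  \]
  shows that $[G_i,G_j]\subseteq G_{i+j}$. Also $G_{s+1}$ is trivial. We take $G=G_0=G_1$, which is a Lie group with the coefficients of the $Q_i$ as a chart, and $\Gamma=G\cap\cT(\ZZ)$.

  \smallskip\noindent\textbf{The coordinates.}
  For each $i$ and each monomial $\mu$ of degree less than $w_i$, the \emph{shear} $\gamma_{i,\mu}^a$ adds $a\mu(v)$ to $v_i$. This is a one-parameter subgroup of $G_j$, where $j=w_i-\deg\mu$ is its \emph{level}. There are at most $(D+1)^s$ shears, and we list them in order of increasing level.

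  Reading off the coefficients of degree $w_i-j$ in each $Q_i$ is a homomorphism from $G_j$ to a real vector space. Its kernel is $G_{j+1}$, and it sends the shears of level $j$ to the coordinate axes. So each element of $G_j$ is uniquely an ordered product of shears of level $j$, times an element of $G_{j+1}$. Iterating gives conditions (i) and (ii), and shows that $T\in G$ has integer coordinates exactly when it has integer coefficients.

  For (iii), two shears involve at most $2s$ variables between them. Their commutator, and the above procedure for finding its coordinates, involve only those variables. Up to relabelling there are only $O_s(1)$ such computations, so the complexity is $O_s(1)$.

  \smallskip\noindent\textbf{The polynomial map.}
  Let $T\in\cT$ be the inverse of $v\mapsto(v_i-P_i(v))_i$, and let $\sigma\in G$ be translation by $(\theta_i)_i$. Then $\Omega_x=T\sigma^x\ZZ^D$.

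  We claim that $T=RZ$, where $Z\in\cT(\ZZ)$, and $R\in\cT$ has the form $(Rv)_i=v_i+R_i(v)$ with all coefficients of $R_i$ in $[0,1)$. Writing $(Tv)_i=v_i+Q_i(v)$ and $(Zv)_i=v_i+Z_i(v)$, we need $Q_i=Z_i+R_i\circ Z$. Proceed in order of weight, and let $Z'$ be the action of $Z$, already constructed, on the variables of weight less than $w_i$. Define $R_i$ by taking the fractional part of each coefficient of $Q_i\circ Z'^{-1}$. Then $Z_i=(Q_i\circ Z'^{-1}-R_i)\circ Z'$ has integer coefficients, which proves the claim.

  Put $g=Z\sigma Z^{-1}$. It lies in $G$ by normality, and $g^N\in\Gamma$ because $N\theta_i\in\ZZ$. Hence $p(x)=g^x\Gamma$ is a polynomial map on $H$. Moreover $\Omega_x=Rg^x\ZZ^D$, so $\psi=F\circ p$, where
  \[
    F(h\Gamma)=\sum_{v\in h\ZZ^D}\chi(Rv)\qquad(h\in G).
  \]
  This is well defined on $G/\Gamma$. At most $4^D$ terms are non-zero, so $\|F\|_\infty\le1$.

  \smallskip\noindent\textbf{The Lipschitz bound.}
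  By the definition of the metric, it suffices to show that
  \[
    F(\gamma^ah\Gamma)-F(h\Gamma)=\sum_{v\in h\ZZ^D}\big(\chi(R\gamma^av)-\chi(Rv)\big)
  \]
  has size at most $\exp(O_s(D))|a|$, for every shear $\gamma^a$ with $|a|\le1$ and every $h\in G$. At most $2\cdot4^D$ terms are non-zero, and in each of them $v$ or $\gamma^av$ lies in $R^{-1}\big((-2,2)^D\big)$. Inverting $R$ takes at most $s$ rounds of back-substitution, so all entries of $v$ and $\gamma^av$ have size at most $(2D)^{O_s(1)}$. As the coefficients of $R$ are at most $1$, it follows that $\|R\gamma^av-Rv\|_1\le(2D)^{O_s(1)}|a|$. Since $\chi$ is $1$-Lipschitz, this gives the required bound.
\end{proof}

\end{document}
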